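# Minimax rates of rank-restricted maximum likelihood estimators of linear dynamical systems

Claude

*Autonomous unpublished manuscript*

**Running Title:** Minimax rates for linear systems

## Abstract

We study two estimation problems for a linear system with $k$ hidden states, $m$ inputs and $p$ outputs, observed for $n$ steps. In the first, noise affects only the measurements. This includes Nemirovski's problem of denoising a sequence that obeys an unknown linear recurrence of order $k$. In the second, noise also drives the state, as in ARMA models and Kalman filtering. For both problems we show that the maximum likelihood estimator restricted to systems of order $k$ has total squared prediction error of order
$$k(m+p)+k\log(1+n/k),$$
and that this order is minimax optimal. The first result needs no condition on the system or the input, and the second needs only bounded gains. Neither requires identifiability, separated poles or a stability margin. For Nemirovski's problem we also find the constant: the minimax risk is $(1+o(1))\sigma^2k\log(n/k)$ whenever $k/n\to0$, the same as for $k$-sparse vectors. The proofs use a likelihood decomposition like that in Paul and Peng (2009), and rest on a volume comparison that remains valid at singular points.

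## 1 Introduction

Linear systems with a hidden state are basic models in signal processing, control and time series analysis. They are commonly fitted by maximizing a Gaussian likelihood over systems of a given order, which is known as the prediction error method. Its classical theory concerns one fixed, stable, identifiable system as $n\to\infty$ (Ljung, 1999). That theory is not uniform over systems of order $k$, since poles may collide, cancel against zeros, or approach the unit circle. The uniform rate has been sought in two settings.

The first goes back to Nemirovski (1992). A signal in $\mathbb C^n$ satisfies an unknown linear recurrence of order $k$ and is observed in white noise of variance $\sigma^2$. The class contains every signal with a $k$-sparse discrete Fourier transform, so the minimax risk is at least of order $\sigma^2k\log(en/k)$. Adaptive filtering gave upper bounds with higher powers of $k$ (Juditsky and Nemirovski, 2009; Harchaoui *et al.*, 2015). Tang, Bhaskar and Recht (2015) obtained $\sigma^2k\log n$ for sinusoids with separated frequencies. For the whole class, the best result known to us is that of Ostrovskii (2024), whose tractable estimator has squared error of order
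$$\sigma^2\{k\log(en)+\log(1/\alpha)\}\,\log^2(ek)\,\log(en/k) \tag{1}$$
with probability $1-\alpha$. This left open whether an unknown recurrence is statistically harder than an unknown sparsity pattern.

The second setting is the identification of a partially observed system from one trajectory. Most finite-sample results analyze a long regression followed by a low-rank step (Tsiamis and Pappas, 2019; Sarkar, Rakhlin and Dahleh, 2021; Oymak and Ozay, 2022). Their bounds grow with a truncation horizon, which diverges as the poles approach the unit circle. Simchowitz, Boczar and Recht (2019) and Bakshi *et al.* (2023) allow poles on the circle, with bounds that involve conditioning constants of the system. A finite-sample theory of the prediction error method is among the open questions in the survey of Tsiamis *et al.* (2023). Stamouli, Ziemann and Pappas (2024) obtained the parametric rate for that method under identifiability, after a burn-in period that depends on the system.

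A related analysis appears in a different subject. Paul and Peng (2009) estimate principal components by maximizing a likelihood over covariances of fixed rank. They split the log-likelihood ratio into a Kullback–Leibler term, a random term and a model bias term. They then control the random term by covering neighborhoods of an optimal parameter within the curved parameter space, so that its intrinsic dimension determines the rate. The order of a linear system is the rank of its Hankel matrix, so our likelihood is also rank-restricted, and we use a similar decomposition.

Their covering, however, comes from the exponential map of the Stiefel manifold, and its use relies on separated eigenvalues. Our parameter space is singular, and we assume no separation. Geodesic convexity, which removes conditioning assumptions for Kronecker covariances (Franks *et al.*, 2026; He and Cheng, 2026), does not help either, since our likelihood is multimodal. Instead we embed the parameter space in a complex algebraic variety. Its dimension and degree control its covering numbers at every point, at every scale, and in every Euclidean norm.

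The volume inequality behind this is due to Lelong (1957), and Gromov (2003) used it to count separated points in complex dynamics. Algebraic counting has also been used in learning theory. Dasgupta and Sontag (1996) bounded the VC dimension of scalar systems by $O(k\log n)$. Zhang and Kileel (2023) gave covering bounds for real varieties, which involve the ambient dimension. The rates below require a bound free of that dimension.

Our contributions are as follows.

- We prove an optimal oracle inequality for systems with measurement noise (Theorem 1). In Nemirovski's problem it replaces (1) by $\sigma^2\{k\log(en/k)+\log(1/\alpha)\}$.
- We determine the asymptotic minimax constant in that problem (Theorem 2).
- We prove matching upper and lower bounds for the prediction error method with process noise (Theorems 3 and 4).

These results are statistical. We do not give a polynomial-time algorithm attaining them.

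Sections 2 and 3 describe the two models and state the results. Sections 4–7 contain the proofs, and Section 8 discusses what remains open. The algebraic facts and an inequality for quadratic forms are proved in the appendices.

## 2 Systems with measurement noise

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix, and $\|\cdot\|_F$ is the Frobenius norm. We write
$$\lambda=\log(1+n/k),\qquad K=k(m+p)+k\lambda .$$

### 2.1 Model

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$. Consider
$$x_t=\mathsf Ax_{t-1}+\mathsf Bu_t,\qquad y_t=\mathsf Cx_t+\sigma\xi_t,\qquad t=1,\dots,n,$$
with $x_t\in\mathbb F^k$ and $x_0=0$. The inputs $u_t\in\mathbb F^m$ are known, and $y_t\in\mathbb F^p$. The noise coordinates are independent standard Gaussian variables in $\mathbb F$, with $\mathbb E|\xi_{ti}|^2=1$. An unknown initial state can be included through one more input channel carrying an impulse.

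The *model space* $\mathcal M_k$ is the closure of the set of all sequences
$$G=(G_0,\dots,G_{n-1}),\qquad G_j=\mathsf C\mathsf A^j\mathsf B\in\mathbb F^{p\times m}.$$
Let $T(G)$ be the block lower triangular Toeplitz matrix whose $(t,s)$ block is $G_{t-s}$. Stacking the inputs and outputs gives $Y=T(G)U+\sigma\xi$.

We do not require the model to be correct. We assume only that $Y=\mu+\sigma\xi$ for some $\mu\in\mathbb F^{np}$. Let $\mathcal S_k$ be the closure of $\{T(G)U:G\in\mathcal M_k\}$. The *restricted maximum likelihood estimator* $\widehat\mu$ is a point of $\mathcal S_k$ nearest to $Y$. An *optimal parameter* $\mu_*$ is a point of $\mathcal S_k$ nearest to $\mu$.

### 2.2 Rate of convergence

**Theorem 1 (measurement noise):** *For all $k,m,p,n\ge1$, every $U$ and $\mu$, and every $\zeta\ge0$, with probability at least $1-e^{-\zeta}$,*
$$\|\widehat\mu-\mu\|\le\|\mu_*-\mu\|+C\sigma\sqrt{K+\zeta}.$$
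*In particular, $\mathbb E\|\widehat\mu-\mu\|^2\le C\sigma^2K$ if $\mu\in\mathcal S_k$.*

The system may be unstable, and the input need not be persistently exciting.

### 2.3 Exact minimax risk

Take $\mathbb F=\mathbb C$, $m=p=1$ and $U=(1,0,\dots,0)^T$, so that $\mathcal S_k=\mathcal M_k\subset\mathbb C^n$. Taking $\mathsf A$ to be a companion matrix shows that this set contains every solution of a recurrence of order $k$. It is therefore the closure of Nemirovski's class. Examples are polynomials of degree less than $k$, and sums of $k$ damped or growing oscillations with arbitrarily close frequencies. Define
$$R(n,k)=\inf_{\widetilde\mu}\ \sup_{\mu\in\mathcal M_k}\mathbb E\|\widetilde\mu-\mu\|^2,$$
where the infimum is over all estimators.

**Theorem 2 (unknown recurrence):** *For $1\le k\le n$,*
$$c\,\sigma^2k\lambda\le R(n,k)\le\sigma^2k\{\lambda+C\log(2+\lambda)\}.$$
*If $k/n\to0$, then $R(n,k)=(1+o(1))\,\sigma^2k\log(n/k)$.*

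The lower bounds come from signals whose frequencies lie on the Fourier grid. Thus off-grid frequencies, damping and repeated poles add nothing to the risk at first order.

**Remark 1:** Every term of $K$ is needed in Theorem 1. Let $\mathbb F=\mathbb C$ and $km\le n$.

- Theorem 2 accounts for the term $k\lambda$.
- Sequences with $G_j=g_je_1^T$ for $j<k$, and $G_j=0$ afterwards, belong to $\mathcal M_k$. With an impulse on the first channel, $\mathcal S_k$ then contains a linear space of dimension $kp$.
- With $G_j=e_1g_j^T$ instead, and impulses on the $m$ channels placed $k$ steps apart, $\mathcal S_k$ contains a linear space of dimension $km$.

Hence the minimax risk for the least favorable input is of order $\sigma^2K$.

## 3 Systems with process noise

### 3.1 Model

The data are now real, and $m=0$ is allowed. Put $z_t=(u_t,y_{t-1})\in\mathbb R^{q}$, where $q=m+p$ and $y_0=0$, and stack these vectors into $Z$. A state space model in innovations form is
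$$x_t=\mathsf Ax_{t-1}+\mathsf Bu_t+\mathsf Le_{t-1},\qquad y_t=\mathsf Cx_t+e_t,$$
with $x_0=0$ and $e_0=0$. Eliminating $e_{t-1}$ gives
$$Y=T(F)Z+e,\qquad F_j=\mathsf C(\mathsf A-\mathsf L\mathsf C)^j[\mathsf B:\mathsf L].$$
So the Kalman predictor $F$ is a system of order $k$ with $q$ inputs.

For $\Lambda>0$, let $\mathcal M_k(\Lambda)$ be the compact set of $F\in\mathcal M_k$, with $q$ inputs, such that $\|T(F)\|\le\Lambda$. This constraint holds whenever the transfer function of $F$ has $H_\infty$ norm at most $\Lambda$. Under the working assumption of isotropic Gaussian innovations, the restricted maximum likelihood estimator is
$$\widehat F\in\arg\min_{F\in\mathcal M_k(\Lambda)}L_n(F),\qquad L_n(F)=\|Y-T(F)Z\|^2 .$$

We make one assumption on the true law.

**A1** The vector $(u_1,y_1,\dots,u_n,y_n)$ is centered Gaussian, and its covariance matrix has operator norm at most $h^2$.

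This covers every stationary Gaussian process with bounded spectral density, including data collected under feedback. Let $\widehat y_t=\mathbb E(y_t\mid z_1,\dots,z_t)$ be the optimal predictor, stacked into $\widehat Y$. For a nonrandom $F$, define
$$d(F)^2=\mathbb E\|T(F)Z-\widehat Y\|^2 .$$
Then $d(\widehat F)^2/n$ is the excess one-step prediction error of the fitted model, averaged over an independent trajectory.

### 3.2 Rate of convergence

**Theorem 3 (process noise):** *Suppose that **A1** holds. For all $k,n\ge1$ and $\zeta\ge0$, with probability at least $1-e^{-\zeta}$,*
$$d(\widehat F)^2\le3\min_{F\in\mathcal M_k(\Lambda)}d(F)^2+C(1+\Lambda)^2h^2(K+\zeta).$$

The first term vanishes for the innovations model above if its predictor lies in $\mathcal M_k(\Lambda)$. A stationary start has the same rate.

**Corollary 1:** *Let $(u_t,y_t)_{t\in\mathbb Z}$ be stationary and satisfy **A1** for every $n$. Suppose that its optimal predictor from the infinite past is a stable system of order $k$ with $H_\infty$ norm at most $\Lambda$. Then*
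$$\mathbb E\,d(\widehat F)^2/n\le C(1+\Lambda)^2h^2K/n .$$

For example, take a scalar, causal and invertible ARMA$(k,k)$ process whose spectral density lies between two positive constants. Its predictor has order $k$, and its gain is bounded in terms of those constants. The excess prediction error is then $O(k\log(1+n/k)/n)$ for $k\le n$, however close the poles and zeros are to each other or to the unit circle.

For the lower bound, let $P_F$ be the law under which $Y=T(F)Z+e$ and all $u_t$ and $e_t$ are independent standard normal vectors. Write $d_F$ for the corresponding loss.

**Theorem 4 (lower bound):** *For $F\in\mathcal M_k(1/2)$, the law $P_F$ satisfies **A1** with $h=2$. If $k\ge4$ and $n\ge3K$, then*
$$\inf_{\widetilde F}\ \sup_{F\in\mathcal M_k(1/2)}\mathbb E_F\,d_F(\widetilde F)^2\ge cK,$$
*where the infimum is over all estimators of $(F_0,\dots,F_{n-1})$, with no restriction on their order.*

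**Remark 2:** For a fixed, identifiable and well-damped system, the classical asymptotic error is of order $k(m+p)/n$. Theorems 3 and 4 show that uniformity over systems of bounded gain costs an additive term of order $k\lambda/n$, and no more.

## 4 Proof of Theorem 1

The proof has three steps.

(i) Place the model space inside a complex variety of small dimension and degree.

(ii) Convert dimension and degree into covering numbers, and hence into a bound on Gaussian fluctuations.

(iii) Insert this bound into the decomposition of the log-likelihood ratio.

### 4.1 Parameter space and its degree

A *variety* will mean an irreducible algebraic subset of some $\mathbb C^N$. A set $S\subset\mathbb C^N$ has *complexity at most $\kappa$* if it lies in a variety $V$ with
$$1+\dim V+\log\deg V\le\kappa .$$
Real sets are viewed as subsets of $\mathbb C^N$. Varieties are closed, so taking the closure of $S$ does not increase its complexity. The next two results are proved in Appendix A.

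**Lemma 1:** *If $S$ has complexity at most $\kappa$, then so does its image under an affine map. Its image under a polynomial map of degree two has complexity at most $2\kappa$.*

**Proposition 1:** *The space $\mathcal M_k$ lies in a variety $V$ with*
$$\dim V\le k(m+p),\qquad \log\deg V\le k\lambda+2k(m+p).$$
*In particular, it has complexity at most $4K$.*

### 4.2 Covering of the parameter space

Let $V$ be a variety of dimension $D\ge1$ and degree $\delta$. For a ball $B(y,r)\subset\mathbb C^N$, put
$$\Theta(y,r)=\frac{\operatorname{vol}_{2D}(V\cap B(y,r))}{\pi^Dr^{2D}/D!}.$$
We use the following classical facts (Lelong, 1957; Chirka, 1989). For every $y$, the function $\Theta(y,r)$ is nondecreasing in $r$ and tends to $\delta$ as $r\to\infty$. For $y\in V$, its limit as $r\to0$ is the multiplicity of $V$ at $y$, which is at least one. Consequently,
$$\Theta(y,r)\le\delta\quad\text{for all }y,\qquad \Theta(y,r)\ge1\quad\text{for }y\in V. \tag{2}$$

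**Proposition 2:** *For every $y\in\mathbb C^N$ and $r,\varepsilon>0$, an $\varepsilon$-separated subset of $V\cap\overline{B(y,r)}$ has at most $\delta(1+2r/\varepsilon)^{2D}$ points.*

**Proof:** The open balls of radius $\varepsilon/2$ around the points are disjoint and lie in $B(y,r+\varepsilon/2)$. If there are $M$ points, (2) gives $M(\varepsilon/2)^{2D}\le\delta(r+\varepsilon/2)^{2D}$. ∎

The bound is trivially true for $D=0$. It involves neither $N$ nor the curvature or singularities of $V$.

### 4.3 Probabilistic bound

**Proposition 3:** *Let $S\subset\mathbb F^N$ have complexity at most $\kappa$, and suppose that $\|x\|\le r$ on $S$. Let $\xi$ be standard Gaussian in $\mathbb F^N$, and put $W=\sup_{x\in S}|\operatorname{Re}\langle x,\xi\rangle|$. Then, for $\zeta\ge0$ and $s\ge1$,*
$$\mathbb P\{W>Cr\sqrt{\kappa+\zeta}\}\le e^{-\zeta},\qquad(\mathbb EW^s)^{1/s}\le Cr\sqrt{\kappa+s}.$$

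**Proof:** A maximal $\varepsilon$-separated subset of $S$ is an $\varepsilon$-net. By Dudley's entropy bound and Proposition 2,
$$\mathbb EW\le r+C\int_0^{2r}\sqrt{\log\delta+2D\log(1+2r/\varepsilon)}\,d\varepsilon\le Cr\sqrt\kappa .$$
Since $W$ is an $r$-Lipschitz function of $\xi$, both claims follow from Gaussian concentration. ∎

### 4.4 Loss decomposition

For $\nu\in\mathcal S_k$,
$$\|Y-\nu\|^2-\|Y-\mu_*\|^2=\|\nu-\mu_*\|^2-2\sigma\operatorname{Re}\langle\xi,\nu-\mu_*\rangle-2\operatorname{Re}\langle\mu-\mu_*,\nu-\mu_*\rangle .$$
Up to a common factor, these are the Kullback–Leibler, random and bias terms. The first and third add up to $\|\nu-\mu\|^2-\|\mu_*-\mu\|^2$.

The difference of two systems of order $k$ has order $2k$, so $\nu-\mu_*\in\mathcal S_{2k}$. This set is a cone. The map $G\mapsto T(G)U$ is linear, so Proposition 1 and Lemma 1 show that $\mathcal S_{2k}$ has complexity at most $8K$. Let $W$ be the supremum in Proposition 3 over the vectors of norm at most one in $\mathcal S_{2k}$.

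Put $a=\|\widehat\mu-\mu\|$ and $b=\|\mu_*-\mu\|$. The left side of the decomposition is nonpositive at $\nu=\widehat\mu$, so
$$a^2-b^2\le2\sigma W\|\widehat\mu-\mu_*\|\le2\sigma W(a+b).$$
Thus $a\le b+2\sigma W$, and Proposition 3 completes the proof. ∎

## 5 Proof of Theorem 2

### 5.1 Lower bounds

The class $\mathcal M_k$ contains every signal whose unitary discrete Fourier transform is real and $k$-sparse. On this subclass, the real part of the transform of $Y$ is sufficient, and its noise is white with variance $\sigma^2/2$.

For $k$-sparse vectors in $\mathbb R^n$ with noise variance $v$, the minimax risk is at least $cvk\lambda$ for all $k\le n$ (Birgé and Massart, 2001). It is $(1+o(1))\,2vk\log(n/k)$ when $k/n\to0$ (Donoho *et al.*, 1992; Johnstone, 2019, Chapter 8). Taking $v=\sigma^2/2$ gives both lower bounds.

### 5.2 Upper bound

We use a small part of the signal-to-noise ratio to localize the signal, and then apply Proposition 2 near that location. Rescale so that $\sigma^2=2$. The noise is then standard Gaussian in $\mathbb R^{2n}$.

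By the minimax theorem for the Gaussian location model (Johnstone, 2019, Chapter 4), $R(n,k)$ is the supremum of the Bayes risks of finitely supported priors on $\mathcal M_k$. Fix such a prior, and let $\theta$ be drawn from it. For the observation $\sqrt t\,\theta+\xi$, let $I(t)$ be its mutual information with $\theta$, and let $\mathcal B(t)$ be the Bayes risk.

The function $\mathcal B$ is nonincreasing, and $I'(t)=\mathcal B(t)/2$ (Guo, Shamai and Verdú, 2005). Put $a=1/(2+\lambda)$, and introduce observations with independent noises,
$$Y_1=\sqrt a\,\theta+\xi_1,\qquad Y_2=\sqrt{1-a}\,\theta+\xi_2 .$$
The statistic $\sqrt a\,Y_1+\sqrt{1-a}\,Y_2$ is sufficient for the pair and has the form $\theta+\xi$. Therefore
$$(1-a)\mathcal B(1)\le2\{I(1)-I(a)\}=2I(\theta;Y_2\mid Y_1). \tag{3}$$

Applying Theorem 1 to $Y_1/\sqrt a$ gives an estimator $\widetilde\theta$ with
$$\mathbb E\|\widetilde\theta-\theta\|^2\le CK/a=Ck(2+\lambda)^2 .$$
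Given $Y_1$ and $j\ge1$, consider the support points of the prior within distance $2^j\sqrt k$ of $\widetilde\theta$. Let $\mathcal N_j$ be a maximal $\sqrt k$-separated subset of them. By Propositions 1 and 2,
$$\log|\mathcal N_j|\le k\lambda+4k+4k\log(1+2^{j+1})\le k\lambda+Ckj .$$

As in Yang and Barron (1999), we bound the information by comparison with a mixture over the nets. Omitting empty nets, define the subprobability measure
$$Q=\sum_{j\ge1}\frac{2^{-j}}{|\mathcal N_j|}\sum_{x\in\mathcal N_j}N(\sqrt{1-a}\,x,I).$$
Let $J$ be the least $j\ge1$ with $\|\theta-\widetilde\theta\|\le2^j\sqrt k$. Some point of $\mathcal N_J$ lies within $\sqrt k$ of $\theta$. Retaining only that component of $Q$ gives
$$\operatorname{KL}\big(N(\sqrt{1-a}\,\theta,I)\,\|\,Q\big)\le k/2+J\log2+\log|\mathcal N_J|\le k\lambda+CkJ .$$
The expectation of the left side is at least $I(\theta;Y_2\mid Y_1)$.

Moreover, $J\le1+\frac12\log_2(1+\|\theta-\widetilde\theta\|^2/k)$, so Jensen's inequality gives $\mathbb EJ\le C\log(2+\lambda)$. Substituting in (3),
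$$\mathcal B(1)\le2\Big(1+\frac1{1+\lambda}\Big)\{k\lambda+Ck\log(2+\lambda)\}\le2k\{\lambda+C'\log(2+\lambda)\},$$
for an absolute constant $C'$. Since $\sigma^2=2$, this is the stated bound. If $k/n\to0$, then $\lambda\sim\log(n/k)\to\infty$, and the last assertion follows. ∎

## 6 Proof of Theorem 3

The regressors now depend on the noise, so the random term is a quadratic form. We need the Hanson–Wright inequality uniformly over an algebraic family, with no logarithmic loss. The following is proved in Appendix B.

**Proposition 4:** *Let $\mathcal Q$ be a set of real square matrices with complexity at most $\kappa$. Suppose that $\|Q\|_F\le f$ and $\|Q\|\le a$ on $\mathcal Q$. If $w$ is standard Gaussian, then with probability at least $1-e^{-\zeta}$,*
$$\sup_{Q\in\mathcal Q}|w^TQw-\operatorname{tr}Q|\le C\{f\sqrt{\kappa+\zeta}+a(\kappa+\zeta)\}.$$

### 6.1 Loss decomposition

Write the data as a linear function of a standard Gaussian vector $w$. Let $e=Y-\widehat Y=Hw$. Each $e_t$ is uncorrelated with $z_1,\dots,z_t$, and hence with the earlier innovations. So $\operatorname{Cov}(e)$ is block diagonal, with blocks bounded by $\operatorname{Cov}(y_t)$. It follows that $\|H\|\le h$.

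Define $\Delta_F$ by
$$\Delta_Fw=T(F)Z-\widehat Y=T(F)Z-Y+e .$$
This matrix is affine in $F$, and $\|\Delta_F\|_F=d(F)$. On $\mathcal M_k(\Lambda)$ we have $\|\Delta_F\|\le(\Lambda+2)h$. The $t$-th block of $\Delta_Fw$ is a linear function of $z_1,\dots,z_t$, so $\operatorname{tr}(H^T\Delta_F)=0$.

Put $Q_F=\Delta_F^T\Delta_F-2H^T\Delta_F$. Then
$$L_n(F)-\|e\|^2=w^TQ_Fw=d(F)^2+(w^TQ_Fw-\operatorname{tr}Q_F). \tag{4}$$
With $v=(\Lambda+3)h$, we have $\|Q_F\|\le v^2$ and $\|Q_F\|_F\le2v\,d(F)$. Proposition 1, with $q$ inputs, and Lemma 1 show that the family $\{Q_F\}$ has complexity at most $16K$.

### 6.2 Bounds on shells

Put $s=K+\zeta\ge1$ and $r_j=2^jv\sqrt s$ for $j\ge0$. Apply Proposition 4 to $\{Q_F:d(F)\le r_j\}$, with $\zeta+j+1$ in place of $\zeta$. By a union bound, with probability at least $1-e^{-\zeta}$,
$$\sup_{d(F)\le r_j}|w^TQ_Fw-\operatorname{tr}Q_F|\le Cv^2s\,2^j\sqrt{j+2}\qquad\text{for all }j\ge0 .$$

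Given $F$, take the least $j$ with $d(F)\le r_j$. If $j\ge1$, then $d(F)^2\ge4^{j-1}v^2s$. Since $C2^j\sqrt{j+2}-4^{j-1}/2$ is bounded above, we obtain
$$|w^TQ_Fw-\operatorname{tr}Q_F|\le\tfrac12d(F)^2+Cv^2s\qquad\text{for all }F\in\mathcal M_k(\Lambda).$$
Let $F_*$ minimize $d$. From (4) and $L_n(\widehat F)\le L_n(F_*)$,
$$\tfrac12d(\widehat F)^2\le\tfrac32d(F_*)^2+2Cv^2s .$$
This proves the theorem. ∎

### 6.3 Proof of Corollary 1

Let $F^0_j=\mathsf C\mathsf A^j\mathsf B$ describe the predictor from the infinite past. That predictor equals $(T(F^0)Z)_t+\rho_t$, where $\rho_t$ is the contribution of the observations before time one. We have $\rho_t=\mathsf C\mathsf A^{t-1}x$ for a single random vector $x\in\mathbb R^k$. Thus $\operatorname{Cov}(\rho)$ has rank at most $k$. Its norm is at most $\Lambda^2h^2$, because convolution with $F^0$ has norm at most $\Lambda$.

By the tower property,
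$$\widehat y_t-(T(F^0)Z)_t=\mathbb E(\rho_t\mid z_1,\dots,z_t).$$
Hence $d(F^0)^2\le\mathbb E\|\rho\|^2\le k\Lambda^2h^2$. Integrating the tail bound of Theorem 3 gives the result. ∎

## 7 Proof of Theorem 4

### 7.1 Reduction to a packing problem

Under $P_F$ we have $(U,e)=(I-N_F)(U,Y)$, where $N_F(U,Y)=(0,T(F)Z)$ and $\|N_F\|\le1/2$. So the covariance of $(U,Y)$ has its eigenvalues in $[4/9,4]$, which proves **A1**.

Apart from the zeros representing $y_0$, the vector $Z$ is a subvector of $(U,Y)$. Therefore
$$d_F(\widetilde F)^2\ge\frac49\sum_j(n-1-j)\|\widetilde F_j-F_j\|_F^2\ge\frac n9\sum_{j<n/2}\|\widetilde F_j-F_j\|_F^2 . \tag{5}$$
The chain rule for the Kullback–Leibler divergence gives
$$\operatorname{KL}(P_F\|P_0)=\tfrac12\mathbb E_F\|T(F)Z\|^2\le2n\sum_j\|F_j\|_F^2 . \tag{6}$$

### 7.2 A family of narrow resonances

Put
$$\eta=q+\lambda=K/k,\qquad s=\lfloor k/4\rfloor,\qquad\ell=\Big\lfloor\frac n{12s\eta}\Big\rfloor,\qquad\tau=3s\ell .$$
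The condition $n\ge3K$ gives $\ell\ge1$, and $\tau\le n/(4\eta)\le n/4$. Also $\log\ell\ge\max\{0,\lambda-\log(12\eta)\}$. Since $\log(12\eta)\le\eta/2+C$ and $q\ge1$, this implies
$$q+\log\ell\ge c\eta . \tag{7}$$

Take vectors $b_1,\dots,b_{s\ell}\in\mathbb R^q$, at most $s$ of them nonzero. Let $\omega_i=2\pi i/\tau$, and define
$$F_j=e_1g_j^T,\qquad g_j=\frac j\tau e^{-j/\tau}\sum_ib_i\cos(j\omega_i),$$
where $e_1$ is the first coordinate vector of $\mathbb R^p$. Each nonzero summand satisfies a real recurrence of order four, so $F\in\mathcal M_k$.

The cosines are orthogonal over each period of length $\tau$. Summing period by period gives, for arbitrary vectors $b_i$,
$$c\tau\sum_i\|b_i\|^2\le\sum_{\tau\le j<2\tau}\|g_j\|^2\le\sum_{j\ge0}\|g_j\|^2\le C\tau\sum_i\|b_i\|^2 . \tag{8}$$

To bound the gain, let $x=e^{-1/\tau}e^{\sqrt{-1}\,\psi}$ with $|\psi|\le\pi$. Then
$$\Big|\frac1\tau\sum_{j\ge0}jx^j\Big|=\frac{|x|}{\tau|1-x|^2}\le\frac{C\tau}{1+\tau^2\psi^2}.$$
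The frequencies $\pm\omega_i$ are $2\pi/\tau$-separated on the circle. Summing over them bounds the $H_\infty$ norm, and hence
$$\|T(F)\|\le C\tau\max_i\|b_i\| . \tag{9}$$

### 7.3 Application of Fano's lemma

Divide the indices $i$ into $s$ blocks of length $\ell$. Fix a $1/2$-separated subset of the unit sphere of $\mathbb R^q$ with at least $\max(2,e^{cq})$ points. In each block, choose one index and set its $b_i$ equal to $\varepsilon$ times one of these points. Set the other $b_i$ in the block to zero. Here $\varepsilon^2=\gamma\eta/(n\tau)$, for a small absolute constant $\gamma$.

By (7), the number of choices in a block has logarithm at least $c\eta$. The Gilbert–Varshamov bound then gives a family $\mathcal F$, with $\log|\mathcal F|\ge cs\eta$, whose distinct members differ in at least $s/4$ blocks. It has the following properties.

- By (9), $\|T(F)\|^2\le C\gamma\tau\eta/n\le C\gamma$. So $\mathcal F\subset\mathcal M_k(1/2)$ for small $\gamma$.
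- By (6) and (8), $\operatorname{KL}(P_F\|P_0)\le C\gamma s\eta$.
- By (8) and $2\tau\le n/2$, distinct members satisfy $n\sum_{j<n/2}\|F_j-F'_j\|_F^2\ge c\gamma s\eta$.

For small $\gamma$, every test among the members of $\mathcal F$ has maximal error probability at least $c$. This follows from Fano's lemma, or from Pinsker's inequality and a two-point comparison if $|\mathcal F|$ is bounded. Together with (5), it gives a minimax risk of at least $cs\eta$. Since $s\ge k/8$, the theorem follows. ∎

## 8 Discussion

The two terms of the rate have separate geometric origins. The term $k(m+p)$ is the dimension of the space of systems. The term $k\log(1+n/k)$ comes from its degree, which plays the role that the number of supports plays in sparse estimation. Dimension and degree do not increase under linear maps. This is why neither the input nor the conditioning of the system enters Theorem 1.

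Several questions remain. Our estimators require a global nonconvex minimization, and the estimator attaining the constant in Theorem 2 is obtained from the minimax theorem. We do not know whether the exact rate can be reached in polynomial time, and (1) remains the best tractable guarantee known to us. Theorem 3 allows poles arbitrarily close to the unit circle, but its constant depends on the gains $h$ and $\Lambda$. It therefore does not give the rate $K/n$ for integrated processes. Finally, we have treated $k$ as given.

## Appendix A: Dimension and degree

We use the following standard facts; see Heintz (1983) and Harris (1992).

**F1** A variety $V$ of dimension $D$ meets a generic affine subspace of codimension $D$ in exactly $\deg V$ points. Such a subspace misses any prescribed proper algebraic subset of $V$.

**F2** The common zeros in $V$ of $r$ polynomials of degree at most $d\ge1$ form a set with at most $d^r\deg V$ irreducible components. Also, $\deg(V\times W)\le\deg V\cdot\deg W$.

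**F3** If $\varphi$ is a polynomial map, the Zariski closure $V'$ of $\varphi(V)$ is a variety with $\dim V'\le\dim V$. The image contains a dense Zariski open subset of $V'$. If the dimensions are equal, the generic fiber is finite.

**Proof of Lemma 1:** Let $\varphi$ have degree at most $d\ge1$. Choose a generic affine subspace $L$ of codimension $D'=\dim V'$. By **F1** and **F3**, the set $V\cap\varphi^{-1}(L)$ is the disjoint union of $\deg V'$ nonempty fibers. It is cut out of $V$ by $D'$ equations of degree at most $d$. So **F2** gives
$$\deg V'\le d^{D'}\deg V .$$
The cases $d=1$ and $d=2$ prove the lemma. ∎

The same count has a refinement. If $\varphi$ is linear and its generic fiber is finite with at least $M$ points, then
$$\deg V'\le(\deg V)/M . \tag{10}$$

**Proof of Proposition 1:** First suppose that $n\ge2k$. Let $X$ be the Zariski closure of the set of sequences $(z^jR)_{0\le j<n}$, where $z\in\mathbb C$ and $R\in\mathbb C^{p\times m}$ has rank at most one. This is the affine cone over the Segre–Veronese embedding of $\mathbb P^1\times\mathbb P^{p-1}\times\mathbb P^{m-1}$ of multidegree $(n-1,1,1)$. Hence $\dim X=m+p$, and
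$$\deg X=(n-1)\frac{(m+p-1)!}{(p-1)!\,(m-1)!}\le n\,3^{m+p}.$$

Let $V$ be the Zariski closure of the image of $X^k$ under $\varphi(x_1,\dots,x_k)=x_1+\dots+x_k$. If $\mathsf A$ is diagonalizable over $\mathbb C$, then $\mathsf C\mathsf A^j\mathsf B=\sum_{i\le k}z_i^jR_i$, with each $R_i$ of rank at most one. Diagonalizable matrices are dense, so $\mathcal M_k\subset V$.

We next show that $\dim V=\dim X^k=k(m+p)$. Consider the map $(z_i,R_i)_{i\le k}\mapsto(\sum_iz_i^jR_i)_{j<n}$ at a point where the $z_i$ are distinct and the $R_i$ have rank one. A tangent vector in the kernel of its differential satisfies
$$\sum_{i=1}^k\big(z_i^j\dot R_i+jz_i^{j-1}\dot z_iR_i\big)=0,\qquad0\le j<2k .$$
The confluent Vandermonde matrix is invertible, so $\dot R_i=0$ and $\dot z_iR_i=0$ for all $i$. The differential is thus injective on a space of dimension $k(m+p)$, which proves the claim.

By **F3**, the generic fiber of $\varphi$ is finite and nonempty. Tuples with two equal entries form a set of smaller dimension, so the generic fiber contains none of them. Permutations therefore act freely on it, and it has at least $k!$ points. By (10) and **F2**,
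$$\deg V\le\frac{(n\,3^{m+p})^k}{k!}\le\Big(\frac{en}k\Big)^k3^{k(m+p)} .$$
Since $m+p\ge2$, this gives $\log\deg V\le k\lambda+2k(m+p)$.

If $n<2k$, apply the construction with length $2k$ and delete the last coordinates. This linear map increases neither dimension nor degree. Hence
$$\log\deg V\le k\log(2e)+k(m+p)\log3\le2k(m+p).\qquad∎$$

## Appendix B: Proof of Proposition 4

We combine Gaussian decoupling (Arcones and Giné, 1993) with the self-bounding argument of Krahmer, Mendelson and Rauhut (2014). Proposition 3 replaces their chaining functional. It can be applied conditionally because complexity does not increase under any linear map, including a random one.

Replacing $Q$ by $(Q+Q^T)/2$ leaves the quadratic form unchanged and increases neither the norms nor the complexity. So we may assume that the matrices are symmetric. For a bounded symmetric family $\mathcal Q$, put
$$X(\mathcal Q)=\sup_{Q\in\mathcal Q}|w^TQw-\operatorname{tr}Q|,\qquad R(\mathcal Q)=\sup_{Q\in\mathcal Q}\|Qw\| .$$
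Let $s=\kappa+\zeta\ge1$, and write $\|\cdot\|_s$ for the $L^s$ norm.

Let $w'$ be an independent copy of $w$. We have
$$w^TQw-w'^TQw'=(w+w')^TQ(w-w'),$$
and the vectors $(w\pm w')/\sqrt2$ are independent and standard Gaussian. Jensen's inequality therefore gives
$$\|X(\mathcal Q)\|_s\le2\Big\|\sup_{Q\in\mathcal Q}|\langle Qw,w'\rangle|\Big\|_s .$$

Given $w$, the set $\{Qw:Q\in\mathcal Q\}$ is a linear image of $\mathcal Q$, and its elements have norm at most $R(\mathcal Q)$. Apply Proposition 3 to $w'$ conditionally on $w$. For every such family of complexity at most $2\kappa$, we obtain
$$\|X(\mathcal Q)\|_s\le C\sqrt s\,\|R(\mathcal Q)\|_s . \tag{11}$$

By Lemma 1, the family $\mathcal Q^2=\{Q^2:Q\in\mathcal Q\}$ has complexity at most $2\kappa$. Moreover,
$$R(\mathcal Q)^2\le f^2+X(\mathcal Q^2),\qquad R(\mathcal Q^2)\le aR(\mathcal Q).$$
Applying (11) to $\mathcal Q^2$ gives
$$\|R(\mathcal Q)\|_s^2\le\|R(\mathcal Q)^2\|_s\le f^2+Ca\sqrt s\,\|R(\mathcal Q)\|_s .$$
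Since $\|R(\mathcal Q)\|_s$ is finite, it is at most $f+Ca\sqrt s$. Then (11) gives
$$\|X(\mathcal Q)\|_s\le C(f\sqrt s+as).$$
By Markov's inequality, $X(\mathcal Q)$ exceeds $\exp(1)$ times this bound with probability at most $e^{-s}\le e^{-\zeta}$. ∎
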